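\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}

\title{Conformal classes realizing the Yamabe invariant need not be Einstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

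\begin{document}

\begin{abstract}
We prove that the Yamabe invariant of $S^2\times\Sigma$, for $\Sigma$ a closed orientable surface of large genus, is attained by a smooth conformal class. This manifold has no Einstein metric, so a class realizing the Yamabe invariant need not contain one. The example comes from a general existence theorem for maximizing classes on four-manifolds whose Yamabe invariant is close to that of the sphere.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The result}

The Yamabe constant of a conformal class $c$ on a closed $n$-manifold $M$, and the Yamabe invariant of $M$, are
\[
I(c)=\min_{g\in c}\frac{\int_M R(g)\,dV_g}{\Vol(g)^{1-2/n}},\qquad Y(M)=\sup_c I(c).
\]
By the solution of the Yamabe problem \cite{schoen84,LP}, the minimum exists and $I(c)\le Y(S^n)$, with equality only for the round sphere. We prove an existence theorem for the supremum.

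\begin{theorem}\label{main}
There is $\eps_0>0$ with the following property. Let $M$ be a closed connected smooth $4$-manifold whose fundamental group is neither infinite cyclic nor a nontrivial free product. If $Y(M)>Y(S^4)-\eps_0$, then some smooth conformal class on $M$ attains $Y(M)$.
\end{theorem}

\begin{corollary}\label{counter}
Let $\Sigma_k$ be the closed orientable surface of genus $k$. For all large $k$, the Yamabe invariant of $S^2\times\Sigma_k$ is attained by a smooth conformal class, and this class contains no Einstein metric.
\end{corollary}

\begin{proof}
We check in Lemma \ref{example} that $Y(S^2\times\Sigma_k)\to Y(S^4)$. Surface groups are freely indecomposable, so Theorem \ref{main} applies. An Einstein $4$-manifold has nonnegative Euler characteristic \cite[6.32]{Besse}, while $\chi(S^2\times\Sigma_k)=4-4k$.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item The supremum is over all conformal classes on $M$. No symmetry is imposed.
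\item Some hypothesis on $\pi_1$ is needed, since $Y(S^1\times S^3)=Y(S^4)$ is not attained \cite{schoen87}.
\item The proof is special to dimension four. It gives neither a value for $\eps_0$ nor a formula for the maximizer.
\end{enumerate}
\end{remarks}

Corollary \ref{counter} gives a negative answer to a long-standing question, which we state following Macbeth.

\begin{question}[{\cite[Question 1.3]{macbeth}}]\label{quest}
If $I(c)=Y(M)$, must $c$ contain an Einstein metric?
\end{question}

Einstein metrics are the critical points of the quotient defining $I$, so the question asks whether Yamabe's minimax procedure, when it converges, finds a critical point. The answer is yes if $c$ has only one unit-volume Yamabe metric \cite{schoen87}, in particular if $Y(M)\le0$. Anderson \cite{anderson} extended this to two Yamabe metrics. Macbeth \cite{macbeth} proved that in general a weighted average of the trace-free Ricci tensors of the Yamabe metrics vanishes. In our examples the average vanishes although none of its terms does.

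To our knowledge, every positive Yamabe invariant previously known to be attained was computed by proving a sharp inequality for a given Einstein metric. This is so for $S^n$, for $\mathbb{CP}^2$ \cite{lebrun}, for $\mathbb{RP}^3$ \cite{BN}, and for the three-dimensional space forms treated in the recent preprints \cite{loren,MWYZ}. Chu and Stern \cite{CS} have solved a dual minimax problem within a symmetry class, again obtaining Einstein metrics. Lower bounds for $Y(S^2\times\Sigma_k)$ were given by Petean and Ruiz \cite{PR}, and three-dimensional classes with nearly maximal Yamabe constant were studied by Mazurowski and Yao \cite{MY}.

\subsection{The technique}

We replace a maximizing sequence by one with bounded geometry. The difficulty is to smooth a conformal class without lowering $I$ at all. Near the value $Y(S^4)$ each Yamabe metric is close to a round ``bubble''. Such bubbles may occur at many places and scales at once, and one deformation must raise the energy of all of them.

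Write the class in a chart as a perturbation $h$ of the flat one, and let $h$ evolve by the heat equation. For a large bubble the energy increases at a rate comparable to $\int|\p^2h|^2$, up to lower-order terms. For a small bubble the energy is that of the sphere minus a nonnegative quadratic form $q(h)$. Since the bubble is a minimizer, translating $h$ cannot increase $q$. The heat flow averages translates, so by convexity it decreases $q$. Thus $I$ increases as long as $h$ is large in $H^2$. In dimension four $H^2$ is the critical Sobolev space, and because the gain is strict we can pass slightly beyond it, using a flow of order $2+2\theta$.

The positive mass theorem shows that the smoothed classes are almost conformally flat. We then bound the number of charts needed to cover $M$ in terms of $\chi(M)$. The limit is a weak maximizer, and Macbeth's Hahn--Banach argument gives an elliptic system from which its smoothness follows.

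Several ingredients are adapted from elsewhere. Section \ref{sect-mass} uses Schoen's test function \cite{schoen84} and the variational proof of rigidity in the positive mass theorem \cite{SY}. The role of the form $q$ in test-function estimates is familiar from Brendle \cite{brendle}, and Lemma \ref{bubble} is a simple case of the type of estimate in \cite{DHR}. Taking limits at typical points, as in Section \ref{sect-global}, follows Benjamini and Schramm \cite{BS}.

\subsection{Outline}

Section \ref{sect-prelim} sets up the function spaces and coordinates. Section \ref{sect-mass} proves that limits are conformally flat, and Section \ref{sect-flow} constructs the smoothing. Section \ref{sect-global} bounds the geometry of a maximizing sequence. Section \ref{sect-end} proves Theorem \ref{main} and treats the example.

\section{Preliminaries}\label{sect-prelim}

\subsection{Notation}

Theorem \ref{main} is trivial for $S^4$. So $M$ will denote a closed connected $4$-manifold not diffeomorphic to $S^4$, and classes on it will have $I(c)>0$. Put $V=\Vol(S^4)$, $\Lambda=Y(S^4)=12\sqrt V$, and
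\[
\eps(c)=\tfrac1{24}\big(\Lambda^2-I(c)^2\big)>0.
\]
Let $L_g=-6\Delta_g+R(g)$, let $E_g(u,v)=\int uL_gv\,dV_g$ and $E_g(u)=E_g(u,u)$, and set
\[
F(g,u)=E_g(u)-6\int u^4dV_g,\qquad \cY(g,u)=\max_tF(g,tu)=\frac{E_g(u)^2}{24\int u^4dV_g}.
\]
A \emph{minimizer} is a function $u>0$ such that $u^2g$ is a Yamabe metric of scalar curvature $12$. It satisfies $L_gu=12u^3$, $\int u^4\le V$ and $F=\cY=6V-\eps$. On $\R^4$ the minimizers are the bubbles
\[
U_\xi(y)=\frac{2\rho}{\rho^2+|y-x|^2},\qquad \xi=(x,\rho),\qquad U=U_{(0,1)}.
\]
We write $B_r=B(0,r)\subset\R^4$, and $\eta$ for a smooth cutoff function. In arguments with sequences we pass to subsequences freely, and often omit the index $j$.

\subsection{A Morrey space}

For $0<\gamma<1$ and $f$ defined on a ball or on $\R^4$, let
\[
m(f;x,r)=\Big(r^{-2}\int_{B(x,r)}|\p f|^2\Big)^{1/2},\qquad \|f\|_\gamma=\sup|f|+\sup_{x,r}r^{-\gamma}m(f;x,r),
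\]
the integral being restricted to the domain of $f$. Call the resulting space $X^\gamma$. We use the following standard facts; see \cite{giaquinta} for the Morrey--Campanato theory.

\begin{itemize}
\item[(M1)] $X^\gamma$ is an algebra and embeds in $C^\gamma$. A bounded sequence in $X^\gamma$ which converges in $H^1$ converges in $X^{\gamma'}$ for $\gamma'<\gamma$.
\item[(M2)] Suppose $\dv(a\,\p w)=\dv f_1+f_2$, with $a$ uniformly close to the identity, $\|f_1\|_{L^2(B(x,r))}\lesssim r^{1+\gamma}$ and $\|f_2\|_{L^1(B(x,r))}\lesssim r^{2+\gamma}$. Then $w$ satisfies interior estimates in $X^\gamma$. Pseudodifferential operators of order zero on a torus are bounded on $X^\gamma$.
\item[(M3)] For $f$ supported in a fixed ball, $\int|\p f|^2v^2\lesssim\|f\|_\gamma^2\int|\p v|^2$. This holds because the Newtonian potential of $|\p f|^2$ is bounded.
\end{itemize}

\subsection{Coordinates}

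For a small symmetric matrix field $h$, define the metric $g_h$ by $g^{ij}\sqrt{\det g}=\delta^{ij}+h^{ij}$. The usual formula for the Einstein--Hilbert Lagrangian gives
\begin{multline}\label{scal}
R\sqrt{\det g}=-\dv\dv h-\tfrac12\Delta\tr h-\tfrac14|\p h|^2+(\dv h,\p\tr h)*\p h\\
+\dv\big(O(h)*\p h\big)+O(h)*\p h*\p h .
\end{multline}
Here $*$ denotes a contraction, and $O(h)$ a smooth function of $h$ vanishing at $0$. By (M3) and the divergence structure of the scalar curvature, $E_g$ is a bounded form on $H^1$ for any metric $g\in X^\gamma$, and depends smoothly on $g$. By mollification, it transforms in the usual way under conformal factors in $X^\gamma$ and coordinate changes with derivative in $X^\gamma$.

We call $h$ \emph{TT} if $\tr h=0$ and $\dv h=0$. Suppose that small TT tensors $h_j$ converge to $h$ uniformly and weakly in $H^1$, and that $|\p(h_j-h)|^2\rightharpoonup\nu$ as measures. Then \eqref{scal} gives, for $\phi,\psi\in H^1\cap C^0$ with $\phi\psi\ge0$ and $\psi$ compactly supported,
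\begin{equation}\label{defect}
\limsup E_{g_{h_j}}(\phi,\psi)\le E_{g_h}(\phi,\psi)-\tfrac18\int\phi\psi\,d\nu .
\end{equation}

\begin{lemma}\label{gauge}
Let $h$ be smooth on a fixed flat torus, with $\|h\|_\gamma$ small. There is a smooth diffeomorphism $y=x+\zeta$, with $\|\p\zeta\|_\gamma\lesssim\|h\|_\gamma$, which takes $[g_h]$ to the class of a TT tensor. Moreover $\|\zeta\|_{C^{1,\gamma/2}}\lesssim\|h\|_{C^{\gamma/2}}$ and
\begin{equation}\label{gauge-local}
\|\eta\,\p\zeta\|_\gamma\le C\|\eta h\|_\gamma+C_\eta\|h\|_{C^{\gamma/2}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A=\p y/\p x$. In the new coordinates the class is represented by the multiple of $A(\delta+h)A^T$ with trace $4$. By Piola's identity this is divergence-free exactly when
\[
\p_i\Big(\frac{4\det A}{\tr(A(\delta+h)A^T)}\,(\delta+h)^{ik}\p_ky\Big)=0 .
\]
This equation has the form $\Delta\zeta+\frac12\nabla\dv\zeta=\dv\big(O(h)+O(|h|^2+|\p\zeta|^2)\big)$, and its left side is elliptic. Hence $\p\zeta=\mathcal T(\cdots)$ with $\mathcal T$ of order zero. The contraction principle applies in $X^\gamma$ and in $C^{\gamma/2}$, and the solution is smooth by elliptic regularity. For \eqref{gauge-local}, multiply by $\eta$, absorb the quadratic terms, and use that $[\eta,\mathcal T]$ maps $C^{\gamma/2}$ to $C^1$.
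\end{proof}

\begin{lemma}\label{flatten}
If $h$ is supported in a fixed ball and $\|h\|_\gamma$ is small, there is $\phi$ with $\|\phi-1\|_\gamma\lesssim\|h\|_\gamma$ and $R(\phi^2g_h)=0$.
\end{lemma}

\begin{proof}
By \eqref{scal} and (M2), the equation $L_{g_h}\phi=0$ can be solved by a Neumann series in $X^\gamma$.
\end{proof}

Conjugating by $\phi$ turns $L_{g_h}$ into a divergence-form operator with no potential. So the Harnack inequality, the H\"older estimate and the two-sided bounds on the Dirichlet Green's function hold for $L_{g_h}$ with uniform constants. If $g=g_h$ on a chart of $M$ and $I([g])\ge1$, then the Sobolev inequality and a partition of unity give, for any smaller ball $B$,
\begin{equation}\label{coercive}
E_g(\psi)\gtrsim\|\psi\|^2_{H^1(B)}\qquad\text{for all }\psi\in H^1(M).
\end{equation}

\begin{lemma}\label{regularity}
Let $g\in X^\gamma$ be a metric and $\mu$ a finite measure, possibly zero, on a bounded set of functions $u\in X^\gamma$. Suppose that, weakly,
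\begin{equation}\label{system}
\Ric(g)=\int\big(3u^4g-6\,du\otimes du\big)\,d\mu(u),\qquad L_gu=12u^3 .
\end{equation}
Then $g$ is smooth in harmonic coordinates.
\end{lemma}

\begin{proof}
Harmonic coordinates have derivatives in $X^\gamma$, so \eqref{system} holds in them. Use the trace of the first equation to eliminate $R$ from the second. Then each component of $g$, and each $u$, solves an equation $\Delta_gw=f$ with $\|f\|_{L^1(B(x,r))}\lesssim r^{2+2\gamma}$. By (M2) we may double the exponent as long as it stays below $1$. Once $2\gamma>1$, Campanato's estimate gives H\"older continuous gradients, and Schauder theory applies. All bounds are uniform in $u$.
\end{proof}

\subsection{The regularity radius}

An exponent $\alpha\in(0,\frac14)$ will be fixed in Proposition \ref{smoothing}. Let $r_g(x)$ be the supremum of those $r\le1$ for which there is an embedding $\varphi:B_1\to M$ with $\varphi(0)=x$ and $\|r^{-2}\varphi^*g-\delta\|_\alpha\le\frac1{100}$. Restricting charts to smaller balls shows that $r_g$ is $2$-Lipschitz. We measure the complexity of $g$ by its \emph{cost}
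\[
\cR(g)=\int_Mr_g^{-5}\,dV_g .
\]
If $g$ and $g^{-1}$ are bounded in $X^\alpha$ in some chart, then $r_g$ is bounded below at its centre. In particular, if $\lambda\asymp r_g$ is smooth with $|d\lambda|\lesssim1$, then $\lambda^{-2}g$ has regularity radius bounded below.

\begin{lemma}\label{limits}
Pointed manifolds $(M_j,g_j)$ with regularity radius bounded below subconverge in $C^0$ to a manifold with an $X^\alpha$ metric $g$. For $\phi\in C^1_c$ we have $E_g(\phi)\ge\lim I([g_j])\,\|\phi\|_{L^4}^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{gauge}, $M_j$ is covered by charts of fixed size in which $g_j=f_{j,i}^2\,g_{h_{j,i}}$, with $h_{j,i}$ TT and small in $X^\alpha$. The transformation law for Christoffel symbols bounds the derivatives of the transition maps in $X^\alpha$. Convergence is then standard \cite[Chapter 11]{petersen}.

Let $f_i=\lim f_{j,i}$ and let $(\psi_i)$ be a $C^1$ partition of unity. Transplant $\phi\ge0$ and the $\psi_i$ to $M_j$, and put $\phi_{j,i}=\phi f_i/f_{j,i}$ and $\phi_j=(\sum\psi_i\phi_{j,i}^2)^{1/2}$. Since $f_i/f_{j,i}\to1$ uniformly and $\sum d\psi_i=0$, the Cauchy--Schwarz inequality gives
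\[
E_{g_j}(\phi_j)\le\sum_iE_{g_j}(\phi_{j,i},\psi_i\phi_{j,i})+o(1)=\sum_iE_{g_{h_{j,i}}}(f_i\phi,\psi_if_i\phi)+o(1).
\]
Now apply \eqref{defect}.
\end{proof}

\section{A positive mass argument}\label{sect-mass}

We use the positive mass theorem in the following form \cite{SY,schoen87,LP}. Suppose that a metric on a closed $4$-manifold has positive Yamabe constant and is Euclidean near a point. Then the Green's function of $L$ with pole there, suitably normalized, is $|y|^{-2}+A+O(|y|)$ with $A\ge0$.

\begin{proposition}\label{flat}
Suppose that $\eps(c_j)\to0$, and that on a chart $B_4\subset M_j$ we have $c_j=[g_{h_j}]$, with $h_j$ TT and $\|h_j\|_\alpha$ below a fixed small constant. Then a subsequence converges strongly in $H^1_{\rm loc}(B_4)$, and the limit $g_h$ is locally conformally flat. On a ball of fixed size about $0$ there are conformally flat coordinates whose differential and its inverse are uniformly bounded in $X^\alpha$.
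\end{proposition}

\begin{proof}
Choose $g_j\in c_j$ equal to $g_{h_j}$ on a slightly smaller ball, and let $h$ and $\nu$ be as in \eqref{defect}.

\emph{Step 1: choice of a point.} Almost every $x$ is an $L^2$ Lebesgue point of $\p h$ at which $\nu$ has a finite density. Fix such a point. In Steps 1 and 2 we use coordinates $y$ on a small ball $B$ centred at $x$, obtained by a quadratic change such that $h(0)=0$ and $m(h;0,r)=o(r)$. The TT condition is not needed in these coordinates.

Write $U_\rho=U_{(0,\rho)}$. As the round metric is Einstein, $\cY(g_h,U_\rho)$ has no term linear in $h$. Each dyadic annulus of radius $r\geq\rho$ contributes $\rho^2\,o_{r\to0}(1)$ to the remainder, and cutting off costs $O(\rho^2)$. So $\cY(g_h,\eta U_\rho)=6V+o(\rho^2|\log\rho|)$. By \eqref{defect} and $\eps(c_j)\to0$ we get $\int\eta^2U_\rho^2\,d\nu=o(\rho^2|\log\rho|)$. Hence $\nu$ has density zero at $x$.

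We can therefore choose $\rho=\rho_j\to0$ so slowly that $\eps(c_j)=o(\rho^2)$ and
\begin{equation}\label{little-o}
m(h_j;0,r)+r^{-2}\|h_j\|_{L^2(B_r)}\le r\,e(r)\qquad(r\ge\rho),
\end{equation}
for a bounded function $e$ with $e(r)\to0$ as $r\to0$. Cut $h_j$ off between the radii $\rho$ and $2\rho$. This gives a tensor $\tilde h$, and a metric $\tilde g$ on $M_j$ which is Euclidean on $B_\rho$. The change tends to zero in $X^{\alpha/2}$, so $I([\tilde g])\ge1$. Let $G_j=|y|^{-2}+A_j+\cdots$ be its Green's function.

\emph{Step 2: $A_j\to0$.} Let $U_0$ be a fixed smooth radial function, rescaled so that it equals $2\rho|y|^{-2}$ for $|y|\ge\rho/2$. Put $f=-6\Delta U_0$ and $\phi_0=L_{\tilde g}^{-1}f$, and write $\phi_0=U_0+v$ on $B$. By the mean value property $v=2\rho(G_j-|y|^{-2})$, and $\int fv=96\pi^2\rho^2A_j$.

To estimate $v$, let $\varpi=(1+|y|/\rho)^{-\kappa}$ on $B$, extended by a constant, with $\kappa>0$ small and fixed. For $v'=\phi_0-\eta U_0$ we have
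\[
E_{\tilde g}(\varpi v')=E_{\tilde g}(v',\varpi^2v')+6\int|d\varpi|^2v'^2 .
\]
The last term is absorbed by \eqref{coercive} and Hardy's inequality. By \eqref{scal} and (M3), the other term on the right is at most $\|\varpi v'\|_{H^1(B)}$ times
\[
C\rho^{1+\kappa}+C\big\|\varpi\,(|\tilde h||\p U_0|+|\p\tilde h|U_0)\big\|_{L^2},
\]
which is $o(\rho)$ by \eqref{little-o}. Thus
\begin{equation}\label{v-small}
\|\varpi v\|_{H^1(B)}=o(\rho).
\end{equation}

Now test $g_j$ with $\phi=\phi_0+\eta(U_\rho-U_0)$, and write $\phi=U_1+v$ on $B$. By convexity $\int\phi^4dV_{g_j}\ge Z:=\int_B(U_1^4+4U_1^3v)\,dV_{g_j}$, and $Z=V+o(\rho)$. Since $\Lambda\sqrt Z=6V+6Z+O((Z-V)^2)$, we obtain
\[
E_{g_j}(\phi)-6Z\ge6V-o(\rho^2).
\]
Subtract from the left side the quantity $E_{\tilde g}(\phi_0)-2\int f\phi_0=-\int fU_0-96\pi^2\rho^2A_j$. The difference is an integral over $B$, which we expand in $(h_j,\tilde h,v)$. The cutoff $\eta$ contributes $O(\rho^3)$. The constant term is $6V+\int fU_0$. The terms linear in $v$ cancel by the equations for $U_\rho$ and $U_0$. The terms linear in $h_j$ and $\tilde h$ vanish, because $U_\rho^2\delta$ is Einstein and $U_0^2\delta$ is flat on the support of $\tilde h$.

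Each remaining term is supported in $B_{2\rho}$, or contains $U_\rho-U_0=O(\rho^3|y|^{-4})$ or $U_\rho^3$. By \eqref{little-o} and \eqref{v-small}, the annulus of radius $2^l\rho$ therefore contributes at most $2^{-l}o(\rho^2)$. Altogether $96\pi^2\rho^2A_j\le o(\rho^2)$. As $A_j\ge0$, this proves $A_j\to0$.

\emph{Step 3: variation of the mass.} Return to the TT coordinates. On compact sets away from $x$, the functions $G_j$ are bounded below by the Dirichlet Green's function. They are bounded above by duality, \eqref{coercive} and the Harnack inequality. So they are bounded in $X^\alpha$ there, and converge to some $G\asymp|\cdot-x|^{-2}$.

Let $k_j$ be smooth, bounded in $X^\alpha$, and supported in such a compact set. Add $tk_j$ to $\tilde h$, for $|t|$ small. The positive mass theorem and the resolvent expansion give
\[
0\le24\pi^2A_j-t\,\dot E_j+O(t^2),\qquad \dot E_j=\frac{d}{dt}\Big|_{t=0}E_{g_{h_j+tk_j}}(G_j),
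\]
where $\dot E_j$ is an integral over the support of $k_j$. Hence $\dot E_j\to0$.

First take $k_j=\eta\,(h_j-h^{(j)})$, where $\eta\ge0$ and the $h^{(j)}\to h$ are mollifications. Then $k_j$ and $\dv k_j$ tend to zero uniformly. Testing $LG_j=0$ against $\eta(G_j-G)$ gives
\[
\limsup\int\eta|\p(G_j-G)|^2\lesssim\|h\|_\infty^2\int\eta G^2d\nu .
\]
So \eqref{scal} yields $\limsup\dot E_j\le-\frac14\int\eta G^2d\nu$. Thus $\nu=0$, and $h_j$ and $G_j$ converge strongly. Next take $k_j$ independent of $j$. We find that $G^2g_h$ is weakly Ricci-flat away from $x$, hence smooth by Lemma \ref{regularity}.

Two different poles give two conformally related Ricci-flat metrics, whose ratio is analytic and nonconstant. As Brinkmann observed \cite{brinkmann}, the gradient of the ratio then annihilates the Weyl tensor $W$. In dimension four $W_{iabc}W_j{}^{abc}$ is a multiple of the metric, so $W=0$. Finally, if $|x|>2$, Euclidean coordinates $z$ for the flat metric $G^2g_h$ satisfy $\p^2z=\Gamma*\p z$ on $B_1$. This gives the last assertion.
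\end{proof}

\section{Smoothing without lowering the Yamabe constant}\label{sect-flow}

In this section $h$ is smooth, supported in $B_5$, and TT on $B_4$. The class $c$ equals $[g_h]$ on a chart $B_4\subset M$ and is arbitrary elsewhere. Put
\[
N_\xi(h)=\|U_\xi\,\p h\|_{L^2},\qquad\text{so that}\qquad m(h;x,\rho)\lesssim N_\xi(h)\lesssim\sum_{l\ge0}2^{-l}m(h;x,2^l\rho).
\]
A \emph{$\delta$-profile} is a function $\tau(x,\rho)=\min(\omega(x)\rho^\alpha,\delta)$ on $\R^4\times(0,1]$, where $\delta\le\omega\le1$ and $|\p\omega|\le\delta^{-1}$. If $N_\xi(h)\le\tau(\xi)$ for all $\xi$, then $\|h\|_{\alpha/2}\le C_\alpha\sqrt\delta$.

\begin{proposition}\label{smoothing}
There are constants $0<\alpha<\beta<\frac14$, $\delta_1>0$ and $C$ with the following property. Let $\eps(c)\le\delta\le\delta_1$, and let $\tau$ be a $\delta$-profile with $N_\xi(h)<\tau(\xi)$ for all $\xi$. Then $h$ can be changed by a smooth TT tensor supported in $\overline B_2$, so that the new tensor $h'$ and class $c'$ satisfy
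\[
I(c')\ge I(c),\qquad N_\xi(h')<\tau(\xi)\ \text{ for all }\xi,\qquad \|h'\|_{X^\beta(B_1)}\le C .
\]
\end{proposition}

Call a sequence of pairs $(c,h)$ \emph{small} if the following tend to zero: $\eps=\eps(c)$, $\sup|h|$, $\sup m(h;\cdot,\cdot)$, the best constant in $\int|\p h|^2v^2\le C\int|\p v|^2$, and $\sup|\phi-1|$ for the function $\phi$ of Lemma \ref{flatten}. This notion does not involve $\alpha$.

\subsection{Expansion at a bubble}

Let $\|h\|_*^2=\int U^2|\p h|^2+U^4|h|^2$ and $\|v\|=\|\p v\|_{L^2}$. By Hardy's inequality, $\|h\|_*$ is equivalent to the $H^1(S^4)$ norm of the corresponding variation of the round metric. Let $\cB(h,v)$ be the quadratic Taylor term of $\cY(g_h,U+v)$. The second variation formula at the round sphere \cite[4.60]{Besse} says that
\[
\cB(h,v)=-q(h)+\cB(0,v-v_h),\qquad q(h)=\tfrac14\int_{S^4}|\nabla h^{TT}|^2+2|h^{TT}|^2 .
\]
Here $h^{TT}$ is the transverse-traceless part on $S^4$, and $\|v_h\|\lesssim\|h\|_*$. The form $\cB(0,\cdot)$ is nonnegative, and is coercive orthogonally to the tangent space of $\{tU_\xi\}$ \cite{BE}.

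If $q(h)=0$, then the linearized Weyl tensor $W'(h)$ vanishes. For $H$ TT on $\R^4$, $\Delta^2H$ is a multiple of $\dv\dv W'(H)$. Hence
\begin{equation}\label{liouville}
\text{a TT tensor $H$ on $\R^4$ of sublinear growth, with $W'(H)$ constant, is constant.}
\end{equation}

Given $\xi=(x,\rho)$, let $\bar h$ be the mean of $h$ on $B(x,\rho)$. Pull $g_h$ back by $y\mapsto x+\rho(\delta+\bar h)^{1/2}y$ and multiply it by a constant, to get $g_{h_\xi}$ with $h_\xi$ of mean zero on $B_1$. We call these the \emph{$\xi$-coordinates}. In them $h_\xi$ is divergence-free and $|\tr h_\xi|\le o(1)|h_\xi|$ on the image of $B_4$. Along a small sequence, \eqref{scal} gives
\begin{equation}\label{taylor}
\cY(g_{h_\xi},U+v)=6V+\cB(h_\xi,v)+o\big(\|h_\xi\|_*^2+\|v\|^2\big)\qquad\text{if }\|v\|\to0.
\end{equation}
Indeed, each higher-order term in the energy has either a spare factor $h_\xi$, which is uniformly small, or a factor $v\,\p h_\xi$, whose $L^2$ norm is $o(\|v\|)$.

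\begin{lemma}\label{blowup}
Along a small sequence, suppose that $a\to0$, that $\rho=o(a\dist(x,\p B_4))$ with $x\in B_4$, and that
\begin{equation}\label{growth}
m(h;x,t\rho)\lesssim a\,t^{1/4}\qquad(t\ge1).
\end{equation}
Then $H_j=h_\xi/a$ subconverges weakly to a TT tensor $H$ on $\R^4$ of sublinear growth, and
\[
\eps/a^2\ge q(H)+\tfrac14\int U^2|\p(H_j-H)|^2-o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{growth}, $\|H_j\|_*$ is bounded, with uniformly small tails. Test $c$ with $U+av$, where $v\in C_c^\infty$, cut off near $\p B_4$. The cutoff changes $U$ by $o(a)$ in norm. By \eqref{taylor}, $-\eps/a^2\le\cB(H_j,v)+o(1)$. By \eqref{scal},
\[
\cB(H_j,v)=\cB(H,v)-\tfrac14\int U^2|\p(H_j-H)|^2+o(1).
\]
Now let $v$ approach $v_H$.
\end{proof}

\begin{lemma}\label{morrey}
Along a small sequence, $m(h;x,r)\le C\big(\eps^{1/2}+(r/\dist(x,\p B_4))^{1/4}\big)$ for $x\in B_4$ and $r>0$.
\end{lemma}

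\begin{proof}
Suppose that the best constant tends to infinity. Choose $(x,\rho)$ realizing half of it, and put $a=m(h;x,\rho)$. Then Lemma \ref{blowup} applies and $\eps/a^2\to0$. So $q(H)=0$ and the convergence is strong. By \eqref{liouville} $H$ is constant, whereas $m(H;0,1)=1$.
\end{proof}

\begin{lemma}\label{bubble}
Along a small sequence, let $u$ be minimizers, written relative to $g_h$ on the chart. For a subsequence, one of the following holds.
\begin{enumerate}
\item $u$ is bounded on $B_3$, and $\sup_{B_3}u\lesssim\inf_{B_3}u$.
\item $u\asymp U_\xi$ on $B_{3.7}$, where $|x|\le3.3$ and $\rho\to0$.
\end{enumerate}
In the second case, if $\rho\le\eps^{10}$, then the $\xi$-coordinates can be adjusted by similarities tending to the identity so that
\[
\|\eta u-U\|\lesssim\sqrt\eps,\qquad q(h_\xi)\ge(1-o(1))\,\eps .
\]
Here $\eta$ is a fixed cutoff on the original chart, equal to $1$ on $B_{3.5}$.
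\end{lemma}

\begin{proof}
If $u$ is bounded on $B_{3.2}$, use the Harnack inequality. Otherwise, the usual point selection and the classification of entire solutions \cite{CGS} give $\xi$ such that $u\to U$ locally in the $\xi$-coordinates. This bubble accounts for all of $\int u^4\le V$. Put $r=\rho+|y-x|$. By the small-energy estimate, $ru$ is uniformly small on $B_{3.9}$ where $r/\rho$ is large.

Let $u_*=\max_{\p B_{3.8}}u$. Green's representation gives
\[
u(y)\lesssim u_*+\int_{B_{3.8}}|y-z|^{-2}u(z)^3\,dz .
\]
The kernel $|y-z|^{-2}r(z)^{-2}$ maps each of $r^{-3/2}$ and $r^{-1/2}$ to at most a multiple of itself. By absorption, $u\lesssim\rho^{1/2}r^{-3/2}+u_*r^{-1/2}$. Substituting once more gives $u\lesssim\rho r^{-2}+u_*$.

Now let $\psi$ vanish on $B(x,s)$ and equal $1$ on $M\setminus B(x,2s)$, with $s$ small and fixed. Then
\[
I(c)\|\psi u\|_{L^4}^2\le E(\psi u)=12\int\psi^2u^4+6\int|d\psi|^2u^2 .
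\]
The first term on the right is $o(1)\|\psi u\|_{L^4}^2$, and $\|\psi u\|_{L^4}\gtrsim u_*$ by the Harnack inequality. So $u_*\lesssim s(\rho s^{-2}+u_*)$, whence $u_*\lesssim\rho$. The lower bound for $u$ also follows from Green's representation.

If $\rho\le\eps^{10}$, Lemma \ref{morrey} gives \eqref{growth} with $a=\sqrt\eps$, so $\|h_\xi\|_*\lesssim\sqrt\eps$. Also $E(\eta u)=12\int(\eta u)^4+O(\rho^2)$, so that $\cY(g_h,\eta u)\le6V-\eps+O(\rho^2)$. Choose the nearest multiple of a bubble, and write $\eta u=t(U+v)$ with $v$ orthogonal to the tangent space. By \eqref{taylor},
\[
\cB(0,v-v_{h_\xi})\le q(h_\xi)-\eps+o(\eps+\|v\|^2).
\]
This gives $\|v\|\lesssim\sqrt\eps$ and the bound on $q$. The identity for $E(\eta u)$ then gives $t=1+O(\sqrt\eps)$.
\end{proof}

\subsection{A monotonicity inequality}

Let $\Pi$ be the $L^2$ projection onto TT tensors on $\R^4$. The symbol of $\Delta^2\Pi$ is a polynomial, so $\Delta^2\Pi$ is a differential operator. On $B_2$ put $d=(4-|y|^2)^2$ and $\chi=\exp(-d^{-1/2})$, and extend both by zero. Then $|\p^l\chi|\lesssim\chi d^{-l}$. For $0<\theta<\frac14$ define
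\[
\cA h=\Delta^2\Pi\big(\chi\,|D|^{2\theta-2}h\big),\qquad |D|=\sqrt{-\Delta}.
\]
This tensor is TT and supported in $\overline B_2$. Since $h$ is TT on $B_4$,
\begin{equation}\label{A}
\cA h=\chi|D|^{2+2\theta}h+\sum_{l=1}^4\p^l\chi*\p^{4-l}|D|^{2\theta-2}h+\chi\,\mathcal S h ,
\end{equation}
where $\mathcal Sh$ is bounded in every $C^l(B_3)$ by a multiple of $\sup|h|$.

We consider two kinds of pairs $(u,T)$.
\begin{itemize}
\item[(a)] $u$ is a minimizer, and $T=-u^2(\Ric(\tilde g)-3\tilde g)$ with $\tilde g=u^2g_h$.
\item[(b)] $u=U_\xi$ and $T=-\frac12\dv(U_\xi^2\,\p h)$, where $N_\xi(h)=\tau(\xi)$ or $\xi=(0,1)$.
\end{itemize}
When $h$ moves in the direction $-\cA h$, the number $\int\langle T,\cA h\rangle$ is the derivative of $F(g_h,u)$ in case (a), and of $-\frac14N_\xi(h)^2$ in case (b).

\begin{lemma}\label{key}
There is $\theta\in(0,\frac14)$ such that for each $\alpha\in(0,\frac14)$ and all sufficiently small $\delta$ the following holds. Suppose that $\eps\le\delta$, that $N_\xi(h)\le\tau(\xi)$ for a $\delta$-profile $\tau$ and all $\xi$, and that $\|h\|_{H^{2+\theta}(B_1)}\ge\eps^{-30}$. Then, in both cases (a) and (b),
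\[
\int\langle T,\cA h\rangle>\underline u^2,\qquad\text{where }\ \underline u=\inf_{B_3}u .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\theta\to0$, and with $\delta$ so small in terms of $\alpha$ that they form a small sequence. No constant below depends on $\theta$ or $\alpha$. By Lemma \ref{bubble}, in both cases
\[
u\asymp\underline u\,(\rho+|y-x|)^{-2}\qquad\text{on }B_3 ,
\]
where we take $(x,\rho)=(0,1)$ if $u$ is comparable to a constant.

\emph{Step 1: a local estimate.} Take a Whitney cover of $B_2$ by balls $B^i$, whose radii $s_i$ are a small fixed multiple of $\min(d,\rho+|y-x|)$ at their centres. On $8B^i$ the functions $u,\chi,d$ are comparable to constants $u_i,\chi_i,d_i$. Let $\sum\psi_i^2=1$ be a subordinate partition. We rescale $B^i$ to the unit ball, compute all local norms there, and put
\[
w_i=\chi_iu_i^2s_i^{-2\theta},\qquad n_i=\|\p h\|_{H^{1+\theta}(4B^i)}.
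\]
We claim that on $B^i$
\begin{equation}\label{split}
\begin{aligned}
u_i^{-2}s_i^2\,T&=-\tfrac12p^2\Delta h+T'+T'',\\
\chi_i^{-1}s_i^{2+2\theta}\cA h&=\chi_i^{-1}\chi\,|D|^{2+2\theta}\big(\eta(h-\bar h_i)\big)+k'+k'' .
\end{aligned}
\end{equation}
Here $\bar h_i$ is the mean of $h$ on $4B^i$, the function $p\asymp1$ has bounded derivatives, and for every $\kappa>0$
\begin{equation}\label{errors}
\begin{gathered}
m(h;4B^i)\lesssim e_i,\qquad \|T'\|_{H^{1/2}}+\|k'\|_{H^1}\le\kappa n_i+C_\kappa e_i,\\
\|T''\|_{H^\theta}\le o(1)(n_i+e_i),\qquad \|k''\|_{H^{-\theta}}\lesssim s_id_i^{-4}(1+n_i^{3/4}),
\end{gathered}
\end{equation}
with $e_i=1$. A better value of $e_i$ will be available later.

For $\cA h$, the term $k'$ is the nonlocal tail of $|D|^{2+2\theta}$. It is bounded by $\sum_l2^{-2l}m(h;2^lB^i)$. The term $k''$ collects the other terms of \eqref{A}, which have order at most $1+2\theta$, and is estimated by interpolation. For $T$ in case (b), take $p=u/u_i$ and $T''=0$.

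In case (a), $u/u_i$ is uniformly H\"older and solves the Yamabe equation. So it is uniformly $o(1)$-close to a smooth solution $p$ of the corresponding flat equation. Write $u/u_i=p(1+v)$ and $z=(h,v)$. Both $T$ and the scalar curvature are linear in $\p^2z$ and quadratic in $\p z$, with coefficients smooth in $z$. By the Moser and Kato--Ponce product estimates \cite[Chapter 2]{taylor}, their nonlinear parts have $H^\theta$ norm $O(\|z\|_\infty\|z\|_{H^{2+\theta}})$. As $h$ is TT, the scalar curvature equation reads
\[
\Delta v=f'+f'',\qquad\|f'\|_{H^{1/2}}\lesssim\|z\|_{H^{3/2}}+e_i,\qquad\|f''\|_{H^\theta}\le o(1)\|z\|_{H^{2+\theta}} .
\]
Interior estimates and interpolation give $\|z\|_{H^{2+\theta}(3B^i)}\lesssim n_i+e_i$. They also split $\p^2v$ into two terms satisfying the bounds for $T'$ and $T''$. The only other linear second-order term in $T$ is $-\frac12p^2\Delta h$. This proves the claim.

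Pair the two lines of \eqref{split}. G\aa rding's inequality and interpolation give
\begin{equation}\label{local}
\int\psi_i^2\langle T,\cA h\rangle\ge w_i\Big(C^{-1}\|\psi_i\p h\|^2_{H^{1+\theta}}-\kappa n_i^2-C_\kappa\big(e_i^2+(s_id_i^{-4})^2+(s_id_i^{-4})^8\big)\Big).
\end{equation}
Neighbouring balls have comparable weights, so $\sum w_in_i^2\lesssim\sum w_i\|\psi_i\p h\|_{H^{1+\theta}}^2$.

\emph{Step 2: reduction to small bubbles.} Call $B^i$ \emph{near} if $\rho+|y-x|$ is less than a small multiple of $d(x)^4$ on it. On the other balls $\rho+|y-x|\gtrsim d^4$. Since $\chi$ vanishes to infinite order, the last terms of \eqref{local} sum to $O(\underline u^2)$ over those balls. For near balls put $t_i=s_i/\rho$. There are boundedly many of them in each dyadic range of $t_i$, and
\[
w_i\asymp w_0\,t_i^{-4-2\theta},\qquad w_0=\chi(x)\rho^{-2-2\theta}.
\]
Summing \eqref{local}, and using that the lemma fails, we get
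\begin{equation}\label{crude}
\eps^{-60}\underline u^2\lesssim\sum w_in_i^2\lesssim\underline u^2\big(1+\chi(x)\rho^{-5}\big).
\end{equation}
Hence $\rho\le\eps^{10}$ and $\chi(x)\ge\rho^5$. In particular $d(x)\gtrsim|\log\rho|^{-2}$.

\emph{Step 3: passage to the limit.} Put $a=\sqrt\eps$ in case (a), and $a=\tau(\xi)$ in case (b). Then $a\to0$ and $a\ge\eps\rho^{1/4}\ge\rho^{7/20}$. Also \eqref{growth} holds, by Lemma \ref{morrey} or by the profile bound. Let $H$ be the weak limit of $H_j=h_\xi/a$.

For $t_i\le a^{-2/3}$ we have $s_id_i^{-4}=o(a)$, and we claim that \eqref{errors} holds with $e_i=at_i$. This is clear from \eqref{growth}, except for $T$ in case (a). There we repeat the argument in the $\xi$-coordinates of Lemma \ref{bubble}, with $z=(h_\xi,u/U-1)$. Now $T$ and $R-12$ vanish at $z=0$, so there is no inhomogeneous term. The bound $\|\eta u-U\|_{L^4}\lesssim a$ gives $\|z\|_{L^2(8B^i)}\lesssim at_i\to0$, and hence also $\|z\|_\infty\to0$ on $4B^i$. The affine change of coordinates and the trace of $h_\xi$ contribute only to $T''$. This proves the claim.

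The near balls with $t_i>a^{-2/3}$ have total weight $O(w_0a^{8/3})$. Sum \eqref{local} again, and absorb the term $O(\underline u^2)$ by the first inequality of \eqref{crude}. The result is
\[
\sum w_in_i^2\lesssim w_0a^2,\qquad \underline u^2=o(w_0a^2).
\]
So $H_j$ is bounded in $H^{2+\theta}_{\rm loc}$, it converges to $H$ in $\|\cdot\|_*$, and $U\p^2H\in L^2$. By \eqref{split}, the rescaled tensors $T/a$ converge weakly to some $T_\infty$ with $U^{-1}T_\infty\in L^2$.

The balls with $t_i\ge t$, together with those which are not near, contribute at least $-w_0a^2(C\kappa+C_\kappa t^{-2}+o(1))$ to $\int\langle T,\cA h\rangle$. On each of the finitely many others, after division by $a$, the terms $T'$ and $k'$ are precompact in $H^{1/4}$, and $T''$ and $k''$ tend to zero. The pairing of the two principal terms is a squared $H^\theta$ seminorm plus compact terms. Lower semicontinuity therefore gives
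\begin{equation}\label{nonpos}
\int\langle T_\infty,-\Delta H\rangle\le0 .
\end{equation}

\emph{Step 4: translations.} Let $Q=q$ in case (a), and $Q(k)=\frac14\int U^2|\p k|^2$ in case (b). Write $H_y=H(\cdot+y)$. We have
\[
Q(H)>0,\qquad Q(H_y)\le Q(H)\ \text{ for all }y,\qquad \int\langle T_\infty,k\rangle=2Q(H,k).
\]
In case (b) the first two hold because $N_\xi=\tau(\xi)$ and $\tau(x+\rho y,\rho)/\tau(\xi)\to1$. The third is an integration by parts. In case (a), Lemma \ref{bubble} gives $q(H)\ge1$, and Lemma \ref{blowup} at $(x+\rho y,\rho)$ gives $q(H_y)\le1$. For the third, the limiting variation of the round metric preserves scalar curvature. So it is the sum of $H^{TT}$ and a Lie derivative, and $-T_\infty$ is its image under the linearized Einstein operator. By cutting off, the identity holds whenever $\|k\|_*<\infty$ and $Uk\in L^2$.

By polarization, $2Q(H,H-H_y)=Q(H-H_y)+Q(H)-Q(H_y)$. Thus
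\[
\int\langle T_\infty,2H-H_y-H_{-y}\rangle\ge Q(H-H_y)+Q(H-H_{-y}).
\]
Divide by $|y|^2$, let $y\to0$ along each coordinate axis, and add:
\[
\int\langle T_\infty,-\Delta H\rangle\ge2\sum_lQ(\p_lH).
\]
By \eqref{nonpos}, $Q(\p_lH)=0$ for all $l$. In either case $W'(H)$ is constant, so $H$ is constant by \eqref{liouville}. This contradicts $Q(H)>0$.
\end{proof}

\subsection{Proof of Proposition \ref{smoothing}}

Fix $\theta$ as in Lemma \ref{key}, and put $\beta=\theta/122$ and $\alpha=\theta/200$.

The linear equation $\p_th=-\cA h$ has a smooth solution for all $t\ge0$. Indeed, all positive powers of $\chi$ are smooth, so for $f$ TT on $\R^4$ and each $s$ the symbolic calculus gives
\[
\langle\cA f,f\rangle_{H^s}\ge C^{-1}\|\chi^{1/2}f\|_{H^{s+1+\theta}}^2-C\|\chi^{1/4}f\|^2_{H^{s+1/2}}-C\|f\|_{H^s}^2\ge-C\|f\|_{H^s}^2 .
\]
The last step uses $\|\chi^{1/4}f\|^2_{H^{s+1/2}}\lesssim\|\chi^{1/2}f\|_{H^{s+1}}\|f\|_{H^s}+\|f\|^2_{H^s}$. So we can solve for $f=h(t)-h(0)$ by adding a vanishing multiple of $\Delta^2$ to $\cA$. The solution $f$ is TT and supported in $\overline B_2$.

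Run the flow as long as $\|h\|_{H^{2+\theta}(B_1)}>\eps^{-30}$, where $\eps=\eps(c(t))$. The right derivative of $6V-\eps$ is at least the minimum, over minimizers $u$, of the derivative of $F(g_h,u)$; this follows from the compactness of minimizers \cite{anderson,macbeth}. By Lemma \ref{key}(a), $I$ increases while the profile bound holds. Since $h$ is smooth and compactly supported, equality $N_\xi=\tau(\xi)$ can occur only for $\xi$ in a compact set. By Lemma \ref{key}(b) there is no first time at which it occurs.

Finally, $N_{(0,1)}^2$ decreases at a definite rate, so the flow stops in finite time. At that time Lemma \ref{morrey} and the Sobolev embedding give, on $B_1$,
\[
m(h;x,r)\lesssim\min\big(\eps^{1/2}+r^{1/4},\ \eps^{-30}r^\theta\big)\lesssim r^\beta .
\]
For the last step, use the first bound if $\eps\le r^{\theta/61}$ and the second otherwise. \qed

\section{Bounding the geometry}\label{sect-global}

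\subsection{Smooth backgrounds}

Given a metric $b$, write $c^\flat$ for the metric in $c$ with the same volume form as $b$. Norms in $X^\alpha$ are now taken uniformly over coordinate balls of fixed size for $b$.

\begin{proposition}\label{background}
Let $\bar g_j\in c_j$ be metrics on $M_j$ with regularity radius bounded below, and let $\eps(c_j)\to0$. Then there are metrics $b_j$ on $M_j$ with the following properties.
\begin{enumerate}
\item The injectivity radius of $b_j$ is bounded below, its curvature is bounded together with all derivatives, and $W(b_j)\to0$ uniformly.
\item $\bar g_j$ and $\bar g_j^{-1}$ are bounded in $X^\alpha$, and $c_j^\flat-b_j\to0$ uniformly.
\item $E_{b_j}(\phi)\ge(\Lambda-o(1))\|\phi\|_{L^4}^2$ for $\phi$ supported in balls of any fixed radius.
\item There are functions $u_j>0$, with all derivatives of $\log u_j$ bounded, such that $u_j^{-1}L_{b_j}u_j\to0$ uniformly outside one unit ball.
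\item For any open sets $\Omega_j$ there are smooth classes $c_j'$, equal to $c_j$ outside $\Omega_j$, with $I(c_j')\ge I(c_j)$. The difference $c_j'^\flat-b_j$ tends to zero uniformly, is bounded in $X^\alpha$ independently of $\Omega_j$, and tends to zero in $X^\alpha$ at distance at least $1$ from $M_j\setminus\Omega_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{gauge} and Proposition \ref{flat} about an arbitrary sequence of points, and mollify the flat coordinates of the limit. It follows that every point of $M_j$ is the centre of a chart of fixed size, in which $\bar g_j^{\pm1}$ are bounded in $X^\alpha$ and $c_j$ tends uniformly to the Euclidean class. By Liouville's theorem, the transition maps are $o(1)$-close in $C^1$ to M\"obius maps $\gamma_{ki}$.

Choose a cover by such charts $x_k$, divided into a bounded number of families of disjoint charts. We correct one family at a time, replacing $x_k$ by
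\[
x_k+\sum_i\psi_i\,\big(\gamma_{ki}(x_i)-x_k\big).
\]
The sum is over the earlier charts. The cutoffs $\psi_i$ have bounded derivatives in those charts, and sum to $1$ on slightly smaller ones. This change is $C^1$-small and preserves the $X^\alpha$ bounds. At the end, after slight shrinking, the transition maps are $o(1)$-close to M\"obius maps in $C^\infty$. Patching the Euclidean metrics of these charts gives $b_j$, satisfying (1) and (2). Lemma \ref{limits} gives (3).

For (4), let $\phi_j=L^{-1}f_j$ for the metric $c_j^\flat$, with $f_j$ a bump function of fixed small size. The Harnack inequality bounds $\log\phi_j$ locally in $C^\alpha$, up to additive constants. By the strong convergence in Proposition \ref{flat}, normalized pointed limits of $\phi_j$ solve $L_b\phi=0$ off the support of $f_j$. Mollify $\phi_j$ at a fixed scale near this support, and at a scale tending slowly to zero elsewhere.

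For (5), fix a small $\sigma$. Cover the points at distance at least $\frac12$ from $M_j\setminus\Omega_j$ by coordinate balls of radius $\sigma/2$. Divide these into $n_0$ families, in each of which the concentric balls of radius $10\sigma$ are disjoint. The number $n_0$ is independent of $\sigma$. We modify the class on one ball at a time, family by family.

Rescale the ball by $\sigma^{-1}$. The class is given by a trace-free $h$, with $h\to0$ uniformly and $\|h\|_\alpha\le\kappa$; initially $\kappa=C\sigma^\alpha$. Apply the diffeomorphism of Lemma \ref{gauge}, cut off inside $B_{10}$, to make $h$ TT on $B_6$. Then $h\to0$ in $H^1(B_5)$ by Proposition \ref{flat}. Cut $h$ off outside $B_4$, for the purposes of Section \ref{sect-flow}. We have $N_\xi(h)\le\min(C\kappa\rho^\alpha,o(1))$. By \eqref{gauge-local}, we also have $N_\xi(h)=o(1)\rho^\alpha$ for $x$ at a definite distance inside the set on which $h\to0$ in $X^\alpha$ is already known.

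Apply Proposition \ref{smoothing} with $\delta\to0$ slowly, taking $\omega=\delta$ on a slight shrinking of that set and $\omega\le C\kappa$ everywhere. The new tensor has $\|h'\|_\alpha\le C\kappa$. It tends to zero in $X^\alpha$ on the shrunken set, and by interpolation also on $B_1$. Each family multiplies $\kappa$ by a fixed constant, so for $\sigma$ small all $n_0$ families can be treated.
\end{proof}

\subsection{A bound on the cost}

\begin{proposition}\label{cost}
There are $\eps_0>0$ and $C$ with the following property. If $\pi_1(M)$ is as in Theorem \ref{main} and $\Lambda-\eps_0<y<Y(M)$, then $M$ has a smooth metric $g$ with
\[
I([g])\ge y,\qquad\cR(g)\le C\,(1+|\chi(M)|).
\]
\end{proposition}

\begin{proof}
Suppose not. Then there are $M_j$ and $y_j\to\Lambda$, and metrics $g_j$ whose cost is within $1$ of the infimum subject to $I\ge y_j$, such that $\cR(g_j)/(1+|\chi(M_j)|)\to\infty$. Apply Proposition \ref{background} to $\bar g=\lambda^{-2}g$, where $\lambda\asymp r=r_g$. For $\Omega\subset M$ write
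\[
\cR(\Omega)=\int_\Omega r^{-5}dV_g\asymp\int_\Omega r^{-1}dV_b\ge\Vol_b(\Omega).
\]
We will choose a large constant $\Theta$, depending only on the bounds in Proposition \ref{background}, and then a constant $J$, large in terms of $\Theta$.

\emph{Step 1: choice of a region.} A \emph{neck} is an embedded $S^3\times[-J,J]$ of cost at most $\Theta J$, on which some metric $v^2b$, with $v\le\Theta$, is within a small universal constant of the unit cylinder in $C^5$. Each half of a neck has $b$-volume at least $J/C(\Theta)>2$. By the hypothesis on $\pi_1$, the middle sphere of a neck separates $M$ and has a simply connected side.

If there is no neck, let $\Omega=M$. Otherwise choose a neck and a simply connected side whose $b$-volume is within $1$ of the infimum. This side contains no neck, since by van Kampen's theorem such a neck would cut off a simply connected side with volume smaller by $2$.

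At least half of the unit slabs in the outer half of our neck have cost at most $C\Theta$. In the middle part of such a slab $r\ge1/C(\Theta)$, so the slab has $g$-width at least $1/C(\Theta)$. Hence there are $J/C(\Theta)$ slices of the outer half whose $g$-neighbourhoods of radius $3$ are disjoint and lie in the neck. One of these neighbourhoods has cost at most $C(\Theta)$. Let $\Omega$ be the simply connected region which is bounded by that slice and contains the chosen side. Then
\begin{equation}\label{lower}
\cR(\Omega)\ge J/C(\Theta).
\end{equation}
The slice $\p\Omega$ has $b$-diameter at most $C(\Theta)$, and $r\ge1/C(\Theta)$ near it. Applying the Harnack and Schauder estimates to $L_bv=R(v^2b)v^3$ bounds $\log v$ in $C^3$ near $\p\Omega$ by $C(\Theta)$.

\emph{Step 2: comparison.} Let $K_j\to\infty$ sufficiently slowly. Suppose that $\hat b=f^2b$ is a metric on $M$ with $K^{-1}\le f\le K$ and regularity radius at least $r_1$, and that $\log f$ is bounded in $C^1$ by $C(\Theta)$ within $b$-distance $2$ of $\p\Omega$. We claim that
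\begin{equation}\label{compare}
\cR(\Omega)\le C(\Theta,r_1)+C(r_1)\Vol_{\hat b}(\Omega).
\end{equation}
Take $c'$ from Proposition \ref{background}(5). Let $g'\in c'$ equal $g$ outside $\Omega$ and $f^2c'^\flat$ inside, interpolating the conformal factors within distance $1$ of $\p\Omega$. Since $K$ grows slowly, $r_{g'}\gtrsim r_1$ on $\Omega$, apart from a neighbourhood of $\p\Omega$ whose new cost is at most $C(\Theta,r_1)$. Outside $\Omega$ the regularity radius can decrease only within $g$-distance $2$ of $\p\Omega$, and there by a factor at most $C(\Theta,r_1)$. As $I(c')\ge y_j$, we have $\cR(g)\le\cR(g')+1$. This gives \eqref{compare}.

\emph{Step 3: $\cR(\Omega_j)\to\infty$.} Otherwise, along a subsequence, $\Omega\ne M$ and $(\Omega,b)$ converges to a compact simply connected conformally flat manifold with boundary. After a M\"obius transformation, the developing map of a collar of the boundary is close to the standard embedding of an annulus. We can therefore attach a ball to obtain a closed simply connected conformally flat manifold. By Kuiper's theorem \cite{kuiper} this is the round sphere.

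So the limit is conformal to a domain in $\R^4$ close to the unit ball. Transplant the Euclidean conformal factor to $\Omega$, and interpolate it to $1$ outside. Then \eqref{compare} gives $\cR(\Omega)\le C(\Theta)$, with a constant independent of $J$. For $J$ large this contradicts \eqref{lower}.

\emph{Step 4: an almost flat metric.} Let $\tilde b=u^2b$, with $u$ from Proposition \ref{background}(4). The Gauss--Bonnet formula for $\tilde b$ is
\[
8\pi^2\chi(\Omega)=\int_\Omega\Big(\tfrac14|W|^2-\tfrac12|\mathring{\Ric}|^2+\tfrac1{24}R^2\Big)dV_{\tilde b}+O(1).
\]
Here either $\Omega=M$, or $\Omega$ is simply connected and $\chi(\Omega)\ge1$. The integrals of $|W|^2$ and $R^2$ are $o(\Vol_b\Omega)+O(1)$. Therefore
\[
\int_\Omega|\Rm(\tilde b)|^2\,dV_{\tilde b}=o(\cR(\Omega)).
\]
Let $Z$ be the union of $M\setminus\Omega$ and the set where $u^2|\Rm(\tilde b)|\ge\kappa_j$. The function $u^2|\Rm(\tilde b)|$ is uniformly Lipschitz for $b$. So if $\kappa_j\to0$ slowly, $Z\cap\overline\Omega$ is covered by $o(\cR(\Omega))$ unit $b$-balls. Let $K$ grow so slowly that $\kappa K^l\to0$ for every $l$. Put $k=1$ on $Z$ and $k=K$ elsewhere, and define
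\[
\ell(x)=\min_{z\in M}\big(k(z)u(z)+\dist_{\tilde b}(x,z)\big),\qquad\hat b=\ell^{-2}\tilde b .
\]
Then $\ell$ is $1$-Lipschitz for $\tilde b$, $u\lesssim\ell\le ku$, and $\ell^2|\Rm(\tilde b)|\lesssim1$. By Proposition \ref{background}(3), the $\tilde b$-balls of radius $\ell/2$ are not collapsed. So after $\ell$ is smoothed at its own scale, $\hat b$ has regularity radius bounded below, independently of $\Theta$ and $J$.

Let $n$ be the size of a maximal $1$-separated subset $\{x_i\}$ of $(\Omega,\hat b)$. By \eqref{compare} and Step 3,
\begin{equation}\label{many}
\cR(\Omega)\le C_1n,\qquad\text{with $C_1$ independent of $\Theta$ and $J$.}
\end{equation}

Let $Z'=Z\cup\{\ell=Ku\}$. If $\ell(z)=Ku(z)$, then the $\hat b$-ball of radius $\frac12$ about $z$ contains a $b$-ball of radius $C^{-1}\log K$, which lies in $\Omega$. Hence $Z'\cap\overline\Omega$ is covered by $o(n)$ unit $\hat b$-balls. So for all but $o(n)$ of the points $x_i$, the $\hat b$-distance to $Z'$ tends to infinity. Call these points \emph{good}.

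\emph{Step 5: most good points lie on cylinders.} Along any sequence of good points, the metrics $\ell(x_i)^{-2}\tilde b$ subconverge smoothly to a flat manifold. It carries a limiting $1$-Lipschitz function $\ell>0$, and the limit of $\hat b$ is complete. The minimum defining $\ell$ is attained on $Z'$. So in the limit, from every point $x$ there is a geodesic along which $\ell$ decreases at unit rate to $0$.

Develop the ball of radius $\ell(x)$ about $x$ into $\R^4$, and let $p$ be the endpoint of this geodesic. Then $\ell(z)\le|z-p|$ near $x$, with equality at $x$. Thus $\ell^{-2}$ is touched from below at each point by a harmonic function $|z-p|^{-2}$, and so it is subharmonic.

On $M_j$ take cutoffs $\psi_i\ge0$ with bounded derivatives for the smoothed $\hat b$, supported within distance $2$ of $x_i$, bounded below within distance $1$, and summing to $1$ on $\Omega$. The scale-invariant numbers
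\[
t_i=-\int\langle d\psi_i,d(\ell^{-2})\rangle_{\tilde b}\,dV_{\tilde b}
\]
are bounded, and $\sum t_i=O(1)$. Along any sequence of good points they subconverge to $\int\psi\,\Delta(\ell^{-2})\ge0$. Hence $t_i=o(1)$ for all but $o(n)$ indices. Discarding $o(n)$ further points, we may assume that in every limit $\ell^{-2}$ is harmonic everywhere.

By the strong maximum principle, $\ell=|z-p|$ locally in such a limit. So $\log\ell$ has parallel unit gradient for $\hat b$, and the limit of $\hat b$ is a cylinder $\R\times S^3/G$. Its Yamabe constant is at most $|G|^{-1/2}\Lambda$, so $G$ is trivial by Proposition \ref{background}(3).

Thus at least $n/2$ of the $x_i$ are centres of almost round cylinders $S^3\times[-J,J]\subset\Omega$, whose distance from $\p\Omega$ tends to infinity. Their conformal factors $v\asymp u/\ell$ are bounded independently of $\Theta$. Each of them lies in a much longer cylinder, so a point lies in at most $CJ$ of them. By \eqref{many}, one of them has cost at most $2CC_1J$. If $\Theta$ was chosen large enough, it is a neck. This contradicts Step 1: either $M$ has no neck, or this neck lies in the side chosen there.
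\end{proof}

\section{The maximizer}\label{sect-end}

\subsection{Proof of Theorem \ref{main}}

By Proposition \ref{cost} there are metrics $g_j$ on $M$ with $I([g_j])\to Y(M)$ and bounded cost. The ball of radius $r_g(x)/4$ about $x$ has cost $\gtrsim r_g(x)^{-1}$. So the regularity radius is bounded below, and the volume and diameter are bounded above. Lemma \ref{limits} gives an $X^\alpha$ metric $g$, on a manifold $C^1$-diffeomorphic to $M$, with $I([g])\ge Y(M)$.

If $Y(M)=\Lambda$, then $[g]$ is a smooth conformally flat class by Proposition \ref{flat}. Then $M$ is diffeomorphic to $S^4$ by \cite{schoen84}, a case we have excluded. So $Y(M)<\Lambda$.

Smooth the atlas of the limit, by coordinate changes with derivatives in $X^\alpha$. Recall that $C^1$-diffeomorphic smooth manifolds are diffeomorphic. By (M3), $I$ is continuous in $X^{\alpha/2}$. So mollification shows that $I\le Y(M)$ for all $X^\alpha$ metrics, and $g$ maximizes $I$ among them.

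By Lemma \ref{flatten}, $g$ is locally conformal to a continuous metric with no scalar curvature term in its energy. Its local Sobolev constant is therefore the Euclidean one. As $I([g])<\Lambda$, the usual argument \cite{LP} shows that minimizing sequences for $g$ are precompact in $H^1$. So the minimizers form a nonempty compact set $\mathcal F\subset H^1$. They are uniformly positive and bounded in $X^\alpha$.

We now argue as in \cite{macbeth}. Let $k$ be a smooth symmetric tensor. Take minimizers for $g+tk$ and let $t\downarrow0$. Since $I([g+tk])\le I([g])$, we obtain $u\in\mathcal F$ with $D_gF(g,u)[k]\le0$. The functions $u\mapsto D_gF(g,u)[k]$ thus form a linear subspace of $C(\mathcal F)$ containing no strictly positive function. By the Hahn--Banach theorem, there is a probability measure $\mu$ on $\mathcal F$ with
\[
\int D_gF(g,u)[k]\,d\mu(u)=0
\]
for all smooth $k$. By mollification the same holds for all $k\in X^\alpha$.

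Let $w=(\int u^2d\mu)^{1/2}\in X^\alpha$, and replace $(g,u)$ by $(w^2g,u/w)$. This leaves $F$ unchanged and makes $\int u^2d\mu\equiv1$. So $g$ is a critical point of
\[
g\mapsto\int_M\Big(R(g)+6\int|du|_g^2\,d\mu-6\int u^4d\mu\Big)dV_g .
\]
The Euler--Lagrange equation of this functional is the first equation of \eqref{system}, and the second holds because each $u$ is a minimizer. By Lemma \ref{regularity}, $g$ is smooth in harmonic coordinates. These form a smooth atlas, and the resulting manifold is diffeomorphic to $M$. Hence $M$ carries a smooth conformal class with $I=Y(M)$. \qed

\subsection{Products with surfaces}

The remaining lemma is a variant of the covering argument of Akutagawa and Neves \cite{AN}.

\begin{lemma}\label{example}
$Y(S^2\times\Sigma_k)\to\Lambda$ as $k\to\infty$.
\end{lemma}

\begin{proof}
There are hyperbolic metrics on $\Sigma_k$ whose injectivity radii tend to infinity with $k$ \cite{KS}. Fix $t>1$, and let $g_t=g_{S^2}+t\,g_{\rm hyp}$, so that $R(g_t)=2-2/t>0$. On the universal cover, $g_1$ is scalar-flat and conformal to $S^4\setminus S^1$. So for $\phi\in H^1(S^2\times\mathbb H^2)$,
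\[
E_{g_t}(\phi)\ge E_{g_1}(\phi)\ge\Lambda\|\phi\|^2_{L^4(g_1)}=t^{-1/2}\Lambda\|\phi\|_{L^4(g_t)}^2 .
\]
Let $u_k$ be a minimizer for $g_t$ on $S^2\times\Sigma_k$. The $u_k$ are bounded in $H^1$, and the equation gives $\max u_k^2\ge R(g_t)/12$. Take a limit based at the maximum points, rescaling if the maxima are unbounded. We obtain a nonzero finite-energy solution of $Lu=12u^3$ on $S^2\times\mathbb H^2$ or on $\R^4$. In either case the Sobolev inequality gives $12\|u\|_{L^4}^2\ge t^{-1/2}\Lambda$. Since $I([g_t])=12\|u_k\|_{L^4}^2$, Fatou's lemma gives $\liminf_kY(S^2\times\Sigma_k)\ge t^{-1/2}\Lambda$. Now let $t\to1$.
\end{proof}

{\small
\begin{thebibliography}{MWYZ26}

\bibitem[AN07]{AN} K. Akutagawa and A. Neves, 3-manifolds with Yamabe invariant greater than that of $\mathbb{RP}^3$, \emph{J. Differential Geom.} 75 (2007).

\bibitem[And05]{anderson} M. T. Anderson, On uniqueness and differentiability in the space of Yamabe metrics, \emph{Commun. Contemp. Math.} 7 (2005).

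\bibitem[BE91]{BE} G. Bianchi and H. Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} 100 (1991).

\bibitem[Bes87]{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BN04]{BN} H. Bray and A. Neves, Classification of prime 3-manifolds with Yamabe invariant greater than $\mathbb{RP}^3$, \emph{Ann. of Math.} 159 (2004).

\bibitem[Bre07]{brendle} S. Brendle, Convergence of the Yamabe flow in dimension 6 and higher, \emph{Invent. Math.} 170 (2007).

\bibitem[Bri25]{brinkmann} H. W. Brinkmann, Einstein spaces which are mapped conformally on each other, \emph{Math. Ann.} 94 (1925).

\bibitem[BS01]{BS} I. Benjamini and O. Schramm, Recurrence of distributional limits of finite planar graphs, \emph{Electron. J. Probab.} 6 (2001).

\bibitem[CGS89]{CGS} L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.} 42 (1989).

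\bibitem[CS26]{CS} A. C.-P. Chu and D. Stern, A variational construction for Einstein metrics on connected sums of $S^2\times S^2$, arXiv:2610.29882.

\bibitem[DHR04]{DHR} O. Druet, E. Hebey and F. Robert, \emph{Blow-up theory for elliptic PDEs in Riemannian geometry}, Princeton University Press, 2004.

\bibitem[Gia83]{giaquinta} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem[KS24]{KS} M. Katz and S. Sabourau, Logarithmic systolic growth for hyperbolic surfaces in every genus, arXiv:2407.02041.

\bibitem[Kui49]{kuiper} N. H. Kuiper, On conformally-flat spaces in the large, \emph{Ann. of Math.} 50 (1949).

\bibitem[LeB97]{lebrun} C. LeBrun, Yamabe constants and the perturbed Seiberg--Witten equations, \emph{Comm. Anal. Geom.} 5 (1997).

\bibitem[Lor26]{loren} J. Loren, Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness, arXiv:2610.18793.

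\bibitem[LP87]{LP} J. M. Lee and T. H. Parker, The Yamabe problem, \emph{Bull. Amer. Math. Soc.} 17 (1987).

\bibitem[Mac14]{macbeth} H. Macbeth, Conformal classes realizing the Yamabe invariant, arXiv:1411.0193.

\bibitem[MWYZ26]{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces, arXiv:2611.08957.

\bibitem[MY24]{MY} L. Mazurowski and X. Yao, On the stability of the Yamabe invariant of $S^3$, arXiv:2402.00815.

\bibitem[Pet16]{petersen} P. Petersen, \emph{Riemannian geometry}, third edition, Springer, 2016.

\bibitem[PR10]{PR} J. Petean and J. M. Ruiz, Isoperimetric profile comparisons and Yamabe constants, arXiv:1010.3642.

\bibitem[Sch84]{schoen84} R. Schoen, Conformal deformation of a Riemannian metric to constant scalar curvature, \emph{J. Differential Geom.} 20 (1984).

\bibitem[Sch89]{schoen87} R. Schoen, Variational theory for the total scalar curvature functional for Riemannian metrics and related topics, in \emph{Topics in calculus of variations}, Lecture Notes in Math. 1365, Springer, 1989.

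\bibitem[SY79]{SY} R. Schoen and S.-T. Yau, On the proof of the positive mass conjecture in general relativity, \emph{Comm. Math. Phys.} 65 (1979).

\bibitem[Tay00]{taylor} M. E. Taylor, \emph{Tools for PDE}, American Mathematical Society, 2000.

\end{thebibliography}
}

\end{document}
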